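\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\norm{{\mathcal N}}
\newcommand\PP{{\mathcal P}}
\newcommand\KK{{\mathcal K}}
\newcommand\gp{{\mathfrak p}}
\newcommand\gP{{\mathfrak P}}
\newcommand\ord{{\mathrm{ord}}}
\newcommand\height{{\mathrm h}}
\newcommand\hhat{{\widehat{\mathrm h}}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Finding Rational Points on Elliptic Curves\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the points of logarithmic height at most~$h$ on an elliptic curve of any rank over a number field can be found in time quasi-polynomial in~$h$. The time bound is unconditional for curves over~$\Q$ with complex multiplication, and requires a weak form of the Generalized Riemann Hypothesis in general. Over~$\Q$ we also obtain the bound $\exp(h^\eps)$ from a statement on the prime factors of ${p-1}$ whose proof was recently announced.
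\end{abstract}

\section{Introduction}

By the \textsl{Mordell--Weil Theorem}, the points of an elliptic curve~$E$ over a number field~$K$ form a finitely generated group. Two obstacles stand between this theorem and a list of generators. First, no bound for their heights has been proved. Second, a bound does not produce the points: exhaustive search up to logarithmic height~$h$ takes time exponential in~$h$. Manin~\cite{Ma71} removed the first obstacle under the Birch and Swinnerton-Dyer conjecture. But the resulting bound, which is expected to be of the right shape, is exponential in the size of the equation, so that the search is doubly exponential.

This article deals with the second obstacle. Let ${K=\Q(\omega)}$, where~$\omega$ is a root of a monic irreducible ${\varphi\in\Z[T]}$ of degree~$n$, and let~$E$ be the elliptic curve
$$
Y^2=X^3+a_4X+a_6, \qquad a_4,a_6\in\Z[\omega].
$$
Denote by ${s\ge\max\{2,n\}}$ the number of bits in $(\varphi,a_4,a_6)$. A \textsl{search algorithm} is a deterministic algorithm which, given these data and an integer ${h\ge3}$, returns a finite subset of $E(K)$ containing every point~$P$ with ${\height(x(P))\le h}$. Here~$\height$ is the absolute logarithmic height.

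\paragraph{Hypothesis R.}
\textsl{There exists ${\theta\in[1/2,1)}$ such that no Dedekind zeta function has a zero with real part greater than~$\theta$.}

\medskip
The Generalized Riemann Hypothesis is the case ${\theta=1/2}$. Here is our main result.

\begin{theorem}
\label{tmain}
There exist an absolute constant~$c$ and a search algorithm whose running time is at most
\begin{equation}
\label{etime}
\exp\bigl(O((s+\log h)^c)\bigr)
\end{equation}
in each of the following cases.
\begin{enumerate}
\item
${K=\Q}$ and~$E$ has complex multiplication over~$\bar\Q$. The implied constant is then absolute.
\item
$K$ and~$E$ are arbitrary and Hypothesis~R holds. The implied constant then depends only on~$\theta$.
\end{enumerate}
\end{theorem}

The output of this algorithm is always correct; Hypothesis~R enters only in the running time. Over~$\Q$, if we accept a weaker bound, we can replace it by a statement on rational primes.

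\paragraph{Hypothesis S.}
\textsl{For every ${\eta>0}$ and all sufficiently large~$B$, there are at least $B^{1-\eta}$ primes ${p\le B}$ such that no prime factor of ${p-1}$ exceeds~$B^\eta$.}

\medskip
This is a form of a conjecture of Erd\H os. A proof has been announced by OpenAI~\cite{OA26}; since we have not verified it, we keep the statement as a hypothesis.

\begin{theorem}
\label{tsub}
Assume Hypothesis~S. Then for every ${\eps>0}$ there exists a search algorithm for all elliptic curves over~$\Q$ with running time $\exp\bigl(O_\eps(h^\eps+s^c)\bigr)$, where~$c$ is absolute.
\end{theorem}

Theorem~\ref{tmain} removes one exponential from Manin's procedure.

\begin{corollary}
\label{cmw}
Let $E/\Q$ satisfy the Birch and Swinnerton-Dyer conjecture, including the formula for the leading coefficient. Assume that~$E$ has complex multiplication or that Hypothesis~R holds. Then the rank, the torsion and a basis of $E(\Q)$ can be computed in time $\exp\bigl(O(s^c)\bigr)$, with~$c$ absolute.

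Given a smooth plane cubic over~$\Q$ of bit size~$s$ whose Jacobian satisfies these assumptions, one can, within the same bound, find a rational point on it or show that it has none.
\end{corollary}

For instance, the Birch and Swinnerton-Dyer conjecture alone implies that a rational right triangle of integral area ${A\ge 3}$, if there is one, can be written down in time $\exp\bigl(O((\log A)^c)\bigr)$.

To our knowledge, no bound of the form $\exp(h^\eps)$ for every~$\eps$ was previously known, even under the Generalized Riemann Hypothesis. The lattice method of Elkies~\cite{El00} and descents of fixed order (see Fisher~\cite{Fi08}) lower the constant in an exponential bound. Heegner points~\cite{El94} are far more efficient, but apply only in analytic rank one.

Our starting point is the programme behind the work of Bilu and Strambi \cite{BS10}, continued in~\cite{BSS13}: to make the technique of unramified coverings quantitative enough for solving Diophantine equations. Javanpeykar~\cite{Ja14} has since bounded the Faltings height of a covering curve polynomially in the degree. More recently, Alp\"oge and a collaborator announced a bound for the height of rational points in genus at least~$2$ which is polynomial in the size of the equation (see \cite[Assumption~1]{As26} for the statement). Granted that bound, exhaustive search finds these points in exponential time. Corollary~\ref{cmw} is the conditional counterpart in genus one, where no such height bound is expected.

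The method is the following. Let~$M$ be the product of the first~$k$ primes, with~$k$ of order $\log (sh)$. For every prime ${\ell\mid M}$, the Chevalley--Weil theorem leaves few possibilities for the fibre of ${[\ell]\colon E\to E}$ above the unknown point~$P$, and we try them all. The right choice tells us the class of~$P$ in ${E(\F_\gp)/ME(\F_\gp)}$ for all good primes~$\gp$ at once. This quotient is small for most~$\gp$, but its \textsl{average} order is at least~$2^k$. That is enough for lattice reduction to recover $x(P)$ up to height nearly~$2^k$. For Theorem~\ref{tsub} we add a Kummer covering, which constrains the denominator of~$P$ modulo~$p$; the group~$\F_p^\times$ then takes over the role of $E(\F_p)$.

The reconstruction step adapts the method of H\aa stad and Coppersmith \cite{Ha88,Co97}. This and other borrowed ideas are discussed in Section~\ref{sdisc}.

We do not bound the heights of generators unconditionally, and we make no attempt to render the algorithms practical. It remains open whether~(\ref{etime}) holds unconditionally for all curves, and whether it extends to abelian varieties.

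Sections~\ref{snf} and~\ref{slat} contain auxiliary material. Theorem~\ref{tmain} is proved in Sections~\ref{slaunch}--\ref{sexist}, Corollary~\ref{cmw} in Section~\ref{smw}, and Theorem~\ref{tsub} in Sections~\ref{sden}--\ref{ssub}.

\subsection{Notation and Conventions}

Time is counted in bit operations. Implied constants are absolute unless indicated otherwise. We write~$d_F$ for the discriminant of a number field~$F$ and~$\norm$ for the absolute norm. Put
$$
\Delta=\bigl|6\,\mathrm{disc}(\varphi)\,\norm(4a_4^3+27a_6^2)\bigr|, \qquad\text{so that}\qquad \log\Delta\le s^{O(1)}.
$$
A prime~$\gp$ of~$K$ is \textsl{good} if it has degree~$1$ and does not divide~$\Delta$. Its residue field is~$\F_\gp$. The curve~$E$ has good reduction there, and ${|E(\F_\gp)|\le2\norm\gp}$ by Hasse's bound.

We use the following standard facts freely (see \cite{Le84,Le92}). Polynomials in one variable over a number field, and in two variables over~$\Z$, can be factored in polynomial time. A basis of a sublattice of~$\Z^N$ given by congruences can be found in polynomial time. The ring of integers of a number field, and the primes above~$p$, can be found in time exponential in a power of the size of the defining polynomial and polynomial in~$p$.

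\section{Number Fields and Primes}
\label{snf}

In the first two lemmas~$F$ is a number field of degree~$m$, unramified outside the divisors of an integer ${N\ge2}$.

\begin{lemma}
\label{lfield}
We have ${\log|d_F|\le m(1+2\log m)\log N}$, and~$F$ is generated by an algebraic integer whose minimal polynomial has bit size ${(2m+\log N)^{O(1)}}$.
\end{lemma}

\begin{proof}
At a prime~$\gP$ of ramification index~$e$, the exponent of the different is at most ${e-1+\ord_\gP\, e}$. Hence ${\ord_p\, d_F\le m(1+\log m/\log p)}$, which gives the first claim.

A non-zero algebraic integer has a conjugate of absolute value at least~$1$. By Minkowski's second theorem, $F$ therefore contains~$m$ linearly independent integers whose conjugates are all bounded by $|d_F|^{1/2}$. A linear combination of them is primitive unless its coefficients annihilate a certain non-zero polynomial of degree at most~$m^2$. So some combination with coefficients in ${\{0,\ldots,m^2\}}$ is primitive, and we take that one.
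\end{proof}

\begin{lemma}
\label{lkum}
Let~$\ell$ be a prime, and let ${\gamma\in F^\times}$ satisfy ${\ell\mid\ord_\gP\,\gamma}$ for all ${\gP\nmid N}$. Then $\gamma(F^\times)^\ell$ contains an algebraic integer whose conjugates are bounded by ${(|d_F|^{1/2}N)^\ell}$.
\end{lemma}

\begin{proof}
Write ${(\gamma)=\mathfrak b\mathfrak a^\ell}$, where~$\mathfrak b$ is an integral ideal dividing~$N^\ell$, and define ${\lambda>0}$ by ${\lambda^m=|d_F|^{1/2}(\norm\mathfrak b)^{1/\ell}}$. Minkowski's first theorem gives a non-zero ${z\in\mathfrak a^{-1}}$ with ${|\iota z|\le\lambda|\iota\gamma|^{-1/\ell}}$ for every complex embedding~$\iota$. Take $\gamma z^\ell$.
\end{proof}

\begin{lemma}
\label{lpit}
Assume Hypothesis~R and put ${\theta'=(1+\theta)/2}$. For every number field~$F$ of degree~$m$ and every ${B\ge2}$ we have
$$
\sum_{\deg\gP=1,\ \norm\gP\le B}\log\norm\gP\ \ge\ \frac B2-O_\theta\bigl(B^{\theta'}(m+\log|d_F|)\bigr).
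$$
\end{lemma}

\begin{proof}
With~$\Lambda$ the von Mangoldt function of~$F$, we have
$$
\sum_{\norm\mathfrak a\le B}\Lambda(\mathfrak a)\Bigl(1-\frac{\norm\mathfrak a}B\Bigr)
=-\frac1{2\pi i}\int_{\mathrm{Re}\,z=2}\frac{\zeta_F'}{\zeta_F}(z)\,\frac{B^z\,dz}{z(z+1)}.
$$
Put ${\mathcal L=\log|d_F|+m\log(|\mathrm{Im}\,z|+2)}$. By \cite[Lemmas~5.4 and~5.6]{LO77}, there are $O(\mathcal L)$ non-trivial zeros~$\rho$ with ${|\mathrm{Im}(z-\rho)|\le1}$, and for ${1/2\le\mathrm{Re}\,z\le2}$ the function ${\zeta_F'/\zeta_F+(z-1)^{-1}}$ differs by $O(\mathcal L)$ from the sum of ${(z-\rho)^{-1}}$ over these zeros. So we may move the contour to ${\mathrm{Re}\,z=\theta'}$, where ${\zeta_F'/\zeta_F=O_\theta(\mathcal L)}$. The pole contributes $B/2$ and the new integral gives the error term. The ideals which are not primes of degree~$1$ contribute at most ${mB^{1/2}\log B}$, which is $O(mB^{\theta'})$.
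\end{proof}

The next lemma is due to Alford, Granville and Pomerance \cite[(0.3) and Theorem~2.1]{AGP94}.

\begin{lemma}
\label{lagp}
There is a constant~$C_0$ such that for every sufficiently large~$B$ one can find a set of at most~$C_0$ integers, all greater than $\log B$, with the following property. If ${q\le B^{1/3}}$ is divisible by none of them, then every invertible class modulo~$q$ contains at least ${\pi(B)/(2\phi(q))}$ primes ${p\le B}$. \qed
\end{lemma}

\section{Lattices and Congruences}
\label{slat}

Let ${\Lambda\subset\Z^N}$ be a sublattice of finite index~$I$. We need two results on finding a non-zero ${G\in\Lambda}$ of small Euclidean norm. The algorithm of Lenstra, Lenstra and Lov\'asz~\cite{LLL82} achieves
\begin{equation}
\label{elll}
\|G\|\le2^{N/4}I^{1/N}
\end{equation}
in polynomial time. For a divisor ${\beta\ge2}$ of~$N$, Schnorr's deterministic algorithm~\cite{Sc87} approximates the shortest vector within a factor $\beta^{O(N/\beta)}$, in time $\beta^{O(\beta)}$ times a polynomial. By Minkowski's theorem it achieves
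\begin{equation}
\label{eschnorr}
\|G\|\le\beta^{O(N/\beta)}N^{1/2}I^{1/N}.
\end{equation}

\begin{lemma}
\label{ldec}
Let~$\PP$ be a finite set of good primes, $Q$ the product of their norms, and~$D$ a positive integer with
\begin{equation}
\label{edec}
Q\ge2^{5s^3hD}.
\end{equation}
For ${\gp\in\PP}$ let ${\Sigma_\gp\subset\F_\gp}$ have at most~$D$ elements. Then, in time polynomial in $\log Q$, one can find a non-zero ${G\in\Z[\omega][X]}$ vanishing at every ${\xi\in K}$ such that ${\height(\xi)\le h}$ and
$$
\xi\bmod\gp\in\Sigma_\gp \quad\text{for all ${\gp\in\PP}$ at which~$\xi$ is integral}.
$$
\end{lemma}

\begin{proof}
Identify the polynomials of degree less than~$2D$ over $\Z[\omega]$ with~$\Z^{2nD}$, using the basis $\omega^iX^j$. Those which vanish on~$\Sigma_\gp$ modulo~$\gp$ for every ${\gp\in\PP}$ form a lattice of index at most~$Q^D$. By~(\ref{elll}) we find in it ${G\ne0}$ with ${\|G\|\le2^{nD/2}Q^{1/(2n)}}$. The conjugates of~$\omega$ are bounded by~$2^s$. So, in every complex embedding, the absolute values of the coefficients of~$G$ have sum at most ${2nD\,2^{ns}\|G\|}$.

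Suppose that ${G(\xi)\ne0}$, and let~$\mathfrak d$ be the denominator ideal of~$\xi$. The ideal $G(\xi)\mathfrak d^{2D}$ is integral. It is divisible by every ${\gp\in\PP}$: by construction if ${\gp\nmid\mathfrak d}$, and because ${\deg G<2D}$ if ${\gp\mid\mathfrak d}$. Taking norms, and using ${\norm\mathfrak d\prod_\iota\max\{1,|\iota\xi|\}=\exp(n\height(\xi))}$, we find
$$
Q\le\bigl(2nD\,2^{ns+nD/2}\bigr)^nQ^{1/2}\exp(2nDh).
$$
Hence ${\log Q\le3s^2D+2s^3+4sDh\le3s^3hD}$, contradicting~(\ref{edec}).
\end{proof}

\section{Launching the Proof of Theorem~\ref{tmain}}
\label{slaunch}

Fix a bound ${B\ge3}$ and a prime~$\ell$. An \textsl{$\ell$-pattern} assigns to every good prime ${\gp\nmid\ell}$ of norm at most~$B$ a coset $C_{\gp,\ell}$ of $\ell E(\F_\gp)$ in $E(\F_\gp)$. A point ${P\in E(K)}$ \textsl{follows} the pattern if ${P\bmod\gp\in C_{\gp,\ell}}$ for all these~$\gp$. We first show that a short list of patterns, computed without knowing any point, accounts for all of $E(K)$.

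\begin{proposition}
\label{ppat}
In time $\exp\bigl((s+\ell+\log B)^{O(1)}\bigr)$ one can compute a list of at most $\exp\bigl((s+\ell)^{O(1)}\bigr)$ $\ell$-patterns such that every ${P\in E(K)}$ follows one of them.
\end{proposition}

\begin{proof}
Given~$P$, choose~$R$ with ${\ell R=P}$, and put
\begin{equation}
\label{edatum}
L=K(E[\ell],R), \qquad \kappa(\sigma)=\sigma R-R \quad\bigl(\sigma\in\mathrm{Gal}(L/K)\bigr).
\end{equation}
The extension $L/K$ is Galois, and its group acts faithfully by affine maps on ${R+E[\ell]}$, so ${[L:K]\le\ell^6}$. Multiplication by~$\ell$ is finite \'etale over the localization of the integers of~$K$ away from $\ell\Delta$. Hence $L/\Q$ is unramified outside $\ell\Delta$. By Lemma~\ref{lfield}, the field~$L$ is defined by a polynomial of bit size at most ${(s+\ell)^{c_1}}$, with~$c_1$ absolute.

Call a \textsl{datum} any pair $(L,\kappa)$ of the following kind. The field~$L$ is given by a polynomial of this size together with an embedding of~$K$; it is Galois of degree at most~$\ell^6$ over~$K$, unramified outside $\ell\Delta$, and ${E[\ell]\subset E(L)}$. Further,~$\kappa$ is an arbitrary map ${\mathrm{Gal}(L/K)\to E[\ell]}$. Running through all polynomials and all maps, we list the data in time $\exp\bigl((s+\ell)^{O(1)}\bigr)$.

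Fix a datum. For each~$\gp$ choose a prime~$\gP$ of~$L$ above it. Let ${\sigma\in\mathrm{Gal}(L/K)}$ be its Frobenius element, which also acts on the residue field~$\F_\gP$, and put
$$
C_{\gp,\ell}=\bigl\{\ell R' :\ R'\in E(\F_\gP),\ \ \sigma R'-R'=\kappa(\sigma)\bmod\gP\bigr\}.
$$
Since ${|\F_\gP|\le B^{\ell^6}}$, we can compute this set by inspection. It lies in $E(\F_\gp)$ because ${\ell\kappa(\sigma)=O}$. The admissible points~$R'$, if there are any, form a coset of $E(\F_\gp)$. So $C_{\gp,\ell}$ is empty or a coset of $\ell E(\F_\gp)$. We discard the datum if one of these sets is empty; otherwise we have obtained a pattern.

For the datum~(\ref{edatum}) the reduction of~$R$ is admissible. Hence this datum yields a pattern, and~$P$ follows it.
\end{proof}

\section{Adequate Pairs}
\label{sade}

Let~$M$ be a square-free positive integer, and let $\PP(M,B)$ be the set of good primes ${\gp\nmid M}$ of norm at most~$B$. We call the pair $(M,B)$ \textsl{adequate} if for some positive integer~$D$ the set
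\begin{equation}
\label{epd}
\PP_D=\bigl\{\gp\in\PP(M,B):\ |ME(\F_\gp)|\le D\bigr\}
\end{equation}
satisfies~(\ref{edec}). This can be tested in time polynomial in $s$, $h$, $B$ and $\log M$.

\begin{proposition}
\label{pade}
Given an adequate pair $(M,B)$ such that the prime factors of~$M$ are at most~$y$, one can find all ${P\in E(K)}$ with ${\height(x(P))\le h}$ in time $\exp\bigl((s+y+\log B)^{O(1)}\bigr)$.
\end{proposition}

\begin{proof}
Choose for every prime ${\ell\mid M}$ one pattern from the list of Proposition~\ref{ppat}; there are at most $\exp\bigl((s+y)^{O(1)}\bigr)$ ways to do so. For ${\gp\in\PP_D}$ the intersection $\bigcap_{\ell\mid M}C_{\gp,\ell}$ is a coset of $ME(\F_\gp)$, and thus has at most~$D$ elements. Let~$\Sigma_\gp$ be the set of abscissas of its non-zero points, and apply Lemma~\ref{ldec}; note that ${\log Q\le nB\log B}$. We find the roots of~$G$ in~$K$, and return the points of $E(K)$ with these abscissas.

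Every~$P$ follows all the patterns of at least one choice. If ${\height(x(P))\le h}$, then $x(P)$ is a root of the corresponding~$G$.
\end{proof}

To recognize adequate pairs we use the sum
$$
W(M,B)=\sum_{\gp\in\PP(M,B)}\frac{\log\norm\gp}{|ME(\F_\gp)|}.
$$

\begin{lemma}
\label{ldy}
If ${W(M,B)\ge40s^3h\log B}$, then $(M,B)$ is adequate.
\end{lemma}

\begin{proof}
Let~$Q_D$ be the product of the norms of the primes in~(\ref{epd}). Let~$D$ run through the powers $1,2,4,\ldots$ below~$4B$, which number at most $5\log B$. Every $|ME(\F_\gp)|$ lies in one of the intervals ${(D/2,D]}$, so that ${W(M,B)\le\sum_D2D^{-1}\log Q_D}$. Hence ${\log Q_D\ge4s^3hD}$ for some~$D$.
\end{proof}

\section{Existence of Adequate Pairs}
\label{sexist}

Let~$M_k$ be the product of the first~$k$ primes.

\begin{proposition}
\label{pw}
In both cases of Theorem~\ref{tmain} there is a constant~$C$, absolute in the first case and depending only on~$\theta$ in the second, such that
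$$
W(M_k,B)\ge2^k/C \qquad\text{for all ${k\ge1}$ and ${B\ge(sM_k)^C}$}.
$$
\end{proposition}

\begin{proof}
Write ${M=M_k}$. Let $\nu_\gp(d)$ be the number of points of exact order~$d$ in $E(\F_\gp)$, and put
$$
\Theta(d)=\sum_{\gp\in\PP(M,B)}\nu_\gp(d)\log\norm\gp.
$$
The kernel of multiplication by~$M$ on $E(\F_\gp)$ has $\sum_{d\mid M}\nu_\gp(d)$ elements, and ${|E(\F_\gp)|\le2B}$. Therefore
$$
W(M,B)\ge\frac1{2B}\sum_{d\mid M}\Theta(d).
$$
It suffices to show that ${\Theta(d)\gg B}$ for a positive proportion of the~$2^k$ divisors of~$M$.

\medskip
\textsl{Assume Hypothesis~R.} For ${d\mid M}$ choose ${T\in E(\bar K)}$ of exact order~$d$ and put ${F=K(T)}$. This field has degree ${m\le nM^2}$ and is unramified outside $M\Delta$. So ${\log|d_F|\le(sM)^{O(1)}}$ by Lemma~\ref{lfield}.

For ${\gp\in\PP(M,B)}$, the number of primes of degree~$1$ of~$F$ above~$\gp$ equals the number of $K$-conjugates of~$T$ fixed by a Frobenius element at~$\gp$. These conjugates reduce to distinct points of order~$d$ in $E(\F_\gp)$, so their number is at most $\nu_\gp(d)$. The primes of~$F$ dividing $M\Delta$ contribute at most ${m\log(M\Delta)}$ to the sum in Lemma~\ref{lpit}. Thus
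$$
\Theta(d)\ge B/2-O_\theta\bigl(B^{\theta'}(sM)^{O(1)}\bigr)\ge B/4
$$
if~$C$ is large enough.

\medskip
\textsl{Assume that $E/\Q$ has complex multiplication.} Let $-D_0$ be the discriminant of the field of multiplication. It has class number one, so ${D_0\le163}$. A good prime ${p\equiv-1\bmod D_0}$ is inert in this field, and ${|E(\F_p)|=p+1}$ by Deuring's theorem. If moreover ${d\mid M}$ and ${p\equiv-1\bmod D_0d}$, then $E(\F_p)$ has a point of order~$d$, whence ${\nu_p(d)\ge\phi(d)}$.

For large~$C$ the exceptional integers of Lemma~\ref{lagp} exceed~$163$, and so do not divide~$D_0$. If one of them divides $D_0M$, then some prime ${\ell\mid M}$ occurs in it to a higher power than in~$D_0$. Removing one such~$\ell$ for each of them, we get a divisor~$M'$ of~$M$, with at least ${k-C_0}$ prime factors, such that no exceptional integer divides $D_0M'$.

For ${d\mid M'}$ the lemma gives at least ${J=\pi(B)/(2D_0\phi(d))}$ primes ${p\le B}$ with ${p\equiv-1\bmod D_0d}$. For large~$C$, at least $J/2$ of them exceed~$B^{1/2}$ and do not divide $M\Delta$. Hence ${\Theta(d)\ge\phi(d)J(\log B)/4\gg B}$.
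\end{proof}

\paragraph{Proof of Theorem~\ref{tmain}}
For ${k=2,3,\ldots}$ we test the pairs $(M_k,2^j)$ with ${2\le j\le k^2}$, and apply Proposition~\ref{pade} to the first adequate one. We run exhaustive search in parallel, so that the algorithm stops with a correct output in all circumstances.

Now place ourselves in one of the two cases of the theorem. Take ${k=\lceil C'\log(sh)\rceil}$, with~$C'$ large in terms of~$C$. Since ${\log M_k=O(k\log k)}$, the number ${B=2^{k^2}}$ exceeds $(sM_k)^C$. Also, ${2^k/C\ge40s^3hk^2}$. By Proposition~\ref{pw} and Lemma~\ref{ldy} the pair $(M_k,B)$ is adequate. So the tests end no later than at this~$k$, and Proposition~\ref{pade} is applied with~$y$ and $\log B$ both $O(k^2)$. This gives~(\ref{etime}). \qed

\section{The Mordell--Weil Group}
\label{smw}

Here we prove Corollary~\ref{cmw}. Let ${\hhat(P)=\lim4^{-i}\height(x(2^iP))}$ be the canonical height and~$r$ the rank. We have ${r=O(s)}$ by $2$-descent, and
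\begin{equation}
\label{ediff}
\hhat(P)=\height(x(P))+O(s),
\end{equation}
see~\cite{Si90}. In particular, at most $\exp(O(s))$ rational points satisfy ${\hhat\le1}$. Considering the multiples of a point, we deduce that every non-torsion point has ${\hhat\ge\mu}$, with ${\mu=\exp(-O(s))}$.

The Birch and Swinnerton-Dyer formula implies that the regulator satisfies
$$
\mathrm{Reg}\le\frac{|E(\Q)_{\mathrm{tors}}|^2}\Omega\cdot\frac{|L^{(r)}(E,1)|}{r!},
$$
where~$\Omega$ is the real period. The torsion has order at most~$16$ by Mazur's theorem. The N\'eron differential is an integral multiple of $dX/2Y$, and integration over ${X\ge1+|a_4|+|a_6|}$ gives ${\Omega\ge\exp(-O(s))}$. The conductor is $\exp(O(s))$, so modularity and the convexity bound give ${|L(E,z)|\le\exp(O(s))}$ for ${|z-1|=1}$. By Cauchy's inequality, ${\mathrm{Reg}\le\exp(O(s))}$.

If ${r>0}$, then by Minkowski's second theorem the last successive minimum of~$\hhat$ is at most ${r^r\mu^{1-r}\mathrm{Reg}}$, and there is a basis modulo torsion whose heights are at most~$r^2$ times this. So Theorem~\ref{tmain}, with ${h=\exp(O(s^2))}$, produces in time $\exp(s^{O(1)})$ a list containing the torsion and a basis.

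The Gram determinant of~$j$ points is either~$0$ or at least $(\mu/j)^j$, by Hermite's inequality. By~(\ref{ediff}), $s^{O(1)}$ doublings give the height pairing with enough precision to tell which, and to find a non-zero determinant within $10\%$. We do this for all tuples of $O(s)$ points of the list. The case ${j=1}$ identifies the torsion. The rank is the greatest length of a tuple with non-zero determinant. Among such tuples the bases have determinant $\mathrm{Reg}$ and the others at least $4\,\mathrm{Reg}$, so we can select a basis.

Finally, the classical invariants and covariants of a smooth plane cubic~$\mathcal C$ give an equation of size $O(s)$ for its Jacobian~$E$, and a $3$-covering ${\pi\colon\mathcal C\to E}$; see~\cite{AKM01}. The set $\pi(\mathcal C(\Q))$ is empty or a coset of $3E(\Q)$. It remains to look for a rational point in the fibre of~$\pi$ above each point ${T+\sum b_iP_i}$, where~$T$ is torsion, the~$P_i$ are our basis, and ${b_i\in\{0,1,2\}}$. This is done by elimination and factorization, in total time $\exp(s^{O(1)})$. \qed

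\section{Denominators}
\label{sden}

From now on ${K=\Q}$. For a non-zero ${P\in E(\Q)}$ we write ${x(P)=u/v^2}$ with $u,v$ coprime integers and ${v\ge1}$.

For odd~$q$ let ${\phi_q,\psi_q\in\Z[X]}$ be the division polynomials, also viewed as functions on~$E$ (see \cite[Exercise~3.7]{Si09}). The polynomial~$\phi_q$ is monic of degree~$q^2$, and~$\psi_q$ has degree ${(q^2-1)/2}$ and leading coefficient~$q$. In characteristic~$0$, or in characteristic prime to $q\Delta$, they are coprime and
\begin{gather}
\label{ediv}
x(qR)=\phi_q(R)/\psi_q(R)^2, \qquad \mathrm{div}\,\psi_q=[q]^*(O)-q^2(O),\\
\label{echain}
\psi_q(R)=\psi_\ell\bigl((q/\ell)R\bigr)\,\psi_{q/\ell}(R)^{\ell^2} \qquad(\ell\mid q).
\end{gather}
If~$q$ is prime to $|E(\F_p)|$ and ${Z\in E(\F_p)}$, we write $Z/q$ for the unique point of $E(\F_p)$ whose $q$-th multiple is~$Z$. If ${Z\ne O}$ and ${p\nmid q\Delta}$, then ${\psi_q(Z/q)\in\F_p^\times}$.

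Let~$\ell$ be an odd prime. A \textsl{refined $\ell$-pattern} is an $\ell$-pattern together with an element ${\alpha_{p,\ell}\in\F_p^\times}$ for each good ${p\le B}$ such that~$\ell$ divides ${p-1}$ but not $|E(\F_p)|$. The point~$P$ \textsl{follows} it if it follows the $\ell$-pattern and, for each such~$p$ not dividing~$v$, its reduction~$\bar P$ satisfies
\begin{equation}
\label{eref}
v\bmod p\ \in\ \alpha_{p,\ell}\,\psi_\ell(\bar P/\ell)\,(\F_p^\times)^\ell.
\end{equation}

\begin{proposition}
\label{pref}
Proposition~\ref{ppat} remains true for refined patterns and non-zero points of $E(\Q)$.
\end{proposition}

\begin{proof}
Let ${\ell R'=P}$, and let $\ord$ be the valuation at a prime of $\Q(R')$ not dividing $\ell\Delta$. We claim that
\begin{equation}
\label{eval}
\ord\bigl(v/\psi_\ell(R')\bigr)\equiv0\bmod\ell.
\end{equation}
If $x(R')$ is integral, then so are $\phi_\ell(R')$ and $\psi_\ell(R')$, and one of them is a unit. Then~(\ref{ediv}) gives ${\ord\,v=\ord\,\psi_\ell(R')}$. Otherwise ${\ord\,x(R')=-2j}$ with~$j$ a positive integer. Then ${\ord\,x(P)=-2j}$, so that ${\ord\,v=j}$, while ${\ord\,\psi_\ell(R')=-j(\ell^2-1)}$. This proves~(\ref{eval}).

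Take $R,L,\kappa$ as in~(\ref{edatum}). For ${T\in E[\ell]}$, Lemmas~\ref{lfield} and~\ref{lkum} provide a non-zero algebraic integer
\begin{equation}
\label{egam}
\gamma_T=z_T^\ell\,v/\psi_\ell(R+T), \qquad z_T\in\Q(R+T),
\end{equation}
with conjugates bounded by $\exp\bigl((s+\ell)^{O(1)}\bigr)$. Accordingly, we add to a datum an arbitrary family $(\gamma_T)_{T\in E[\ell]}$ of non-zero integers of~$L$ obeying this bound. Listing their minimal polynomials, we still enumerate all data in time $\exp\bigl((s+\ell)^{O(1)}\bigr)$.

Fix an enlarged datum, a prime~$p$ as in the definition, and $\gP,\sigma$ as before. Since~$\ell$ does not divide $|E(\F_p)|$, the map ${\sigma-1}$ is bijective on $E[\ell]$. So there is a unique~$T$ with ${\kappa(\sigma)+\sigma T-T=O}$. Define $\alpha_{p,\ell}$ as the residue of $\gamma_Tp^{-\ord_\gP\gamma_T}$ modulo~$\gP$, and discard the datum if this residue is not in~$\F_p$.

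For the datum attached to~$P$, the point ${R+T}$ is fixed by~$\sigma$. Hence~$\gP$ embeds ${\Q(R+T)}$ in~$\Q_p$, and ${R+T}$ reduces to $\bar P/\ell$. If ${p\nmid v}$, then ${v/\psi_\ell(R+T)}$ is a $p$-adic unit, and reducing the unit parts of both sides of~(\ref{egam}) gives~(\ref{eref}).
\end{proof}

\section{Curves of Small Degree}
\label{ssmall}

Condition~(\ref{eref}) alone does not restrict~$\bar P$. We show that it does once $(u,v)$ is known to lie on a curve of small degree.

\begin{lemma}
\label{lweil}
Let~$p$ be good, let ${q>1}$ be an odd divisor of ${p-1}$ prime to $|E(\F_p)|$, and let ${\alpha\in\F_p^\times}$. Let ${F\in\F_p[U,V]}$ be non-zero, of degree at most~$e$. Consider the non-zero points ${Z\in E(\F_p)}$ such that
$$
F\bigl(x(Z)\delta^2,\delta\bigr)=0 \quad\text{for some}\quad \delta\in\alpha\,\psi_q(Z/q)\,(\F_p^\times)^q.
$$
Their abscissas take $O\bigl(e^2(p/q+q^3p^{1/2})\bigr)$ values.
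\end{lemma}

\begin{proof}
The polynomial $F(XV^2,V)$ is non-zero. Write it as ${g(X)V^iH(X,V)}$, where~$H$ is primitive as a polynomial in~$V$ and not divisible by~$V$. Then ${\deg_XH\le e}$ and ${\deg_VH\le2e}$. At most~$e$ of our abscissas are roots of~$g$. Each of the others yields~$q$ points ${(\xi,t)\in\F_p^2}$, with ${\xi=x(Z/q)}$, on the curve
$$
\Gamma\colon\quad H\bigl(\phi_q(\xi)/\psi_q(\xi)^2,\ \alpha t^q\psi_q(\xi)\bigr)=0, \qquad t\psi_q(\xi)\ne0,
$$
and different abscissas yield different~$\xi$. The non-zero polynomial $F\bigl(\alpha^2t^{2q}\phi_q(\xi),\alpha t^q\psi_q(\xi)\bigr)$ vanishes on~$\Gamma$, so that ${\deg\Gamma\le2eq^2}$. As~$H$ is primitive,~$\xi$ is non-constant on every component of~$\Gamma$.

We claim that~$\Gamma$ has at most $8e^2$ components over~$\bar\F_p$. Let~$R$ be a generic point of~$E$ over~$\bar\F_p$, and put ${\KK=\bar\F_p(R)}$ and ${\KK_0=\bar\F_p(qR)}$. The extension $\KK/\KK_0$ is separable and unramified. The number of components is at most the number of $\KK$-conjugacy classes of roots~$t$ of ${H\bigl(x(qR),\alpha t^q\psi_q(R)\bigr)}$. Now $H(x(qR),V)$ has at most~$2e$ roots~$\delta$, all non-zero. So it suffices to prove, for each of them, that
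\begin{equation}
\label{ekummer}
t^q-\delta/\bigl(\alpha\psi_q(R)\bigr)
\end{equation}
has at most~$4e$ irreducible factors over $\KK(\delta)$.

Let~$\mathcal O$ be the pull-back to $\KK_0(\delta)$ of the place ${qR=O}$ of~$\KK_0$. It is an effective divisor of degree between~$1$ and~$2e$. The function~$\delta$ is constant or has degree at most~$2e$ on $\KK_0(\delta)$, because ${\deg_XH\le e}$. The divisor ${\mathrm{div}\,\delta-\mathcal O}$ has negative degree, and therefore has a coefficient~$j$ with ${0<|j|\le4e}$.

The extension $\KK(\delta)/\KK_0(\delta)$ is unramified, and by~(\ref{ediv}) the divisor of $\psi_q(R)$ on $\KK(\delta)$ is congruent modulo~$q$ to the pull-back of~$\mathcal O$. Hence $\delta/\psi_q(R)$ has order congruent to~$j$ modulo~$q$ at some place of $\KK(\delta)$. Every root of~(\ref{ekummer}) thus has degree at least ${q/\gcd(j,q)\ge q/(4e)}$ over $\KK(\delta)$. This proves the claim.

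A plane curve of degree~$d$, irreducible over~$\bar\F_p$, has at most ${p+1+d^2p^{1/2}}$ points in~$\F_p^2$. This follows from Weil's bound for singular curves~\cite{AP96} if it is defined over~$\F_p$, and from B\'ezout's theorem otherwise. So~$\Gamma$ has at most ${8e^2(p+1)+4e^2q^4p^{1/2}}$ such points, and it remains to divide by~$q$.
\end{proof}

\section{Proof of Theorem~\ref{tsub}}
\label{ssub}

Fix a rational ${\eta\in(0,1/500]}$. Increasing~$h$, we may assume that it exceeds~$s^3$, $\log\Delta$ and any given constant depending on~$\eta$. Put
$$
B=h^{50}, \qquad y=B^\eta, \qquad \beta=\lceil B^{5\eta}\rceil, \qquad e_0=hB^{5\eta},
$$
and let~$N$ be a multiple of~$\beta$ between $8B^{1+3\eta}$ and $9B^{1+3\eta}$.

\subsection{The Primes}
Let~$m_p$ be the product of the odd primes ${\ell\le y}$ dividing ${p-1}$. Let~$\PP$ be the set of good primes ${p\le B}$ with ${m_p\ge B^{1-3\eta}}$, and~$Q$ their product.

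The number of integers up to~$B$ with a given radical~$\rho$ is at most ${B^\eta\prod_{\ell\mid\rho}(\ell^\eta-1)^{-1}=O_\eta(B^\eta)}$. So only $O_\eta(B^{1-2\eta})$ of them have radical below $2B^{1-3\eta}$. At most~$2h$ primes divide~$\Delta$. Hypothesis~S now gives ${|\PP|\ge B^{1-\eta}/2}$, whence
\begin{equation}
\label{eq}
\log Q\ge B^{1-\eta}.
\end{equation}

Choose for every odd prime ${\ell\le y}$ a refined pattern from the list of Proposition~\ref{pref}. Call a point \textsl{relevant} if it follows all the chosen patterns and ${\height(x(P))\le h}$. Since we try every choice, it suffices to find the relevant points.

For ${p\in\PP}$ write ${m_p=m_p'm_p''}$ with ${m_p''=\gcd(m_p,|E(\F_p)|)}$. Let~$S_p$ be the set of pairs $(Z,\delta)$, where ${Z\in E(\F_p)}$ is non-zero and ${\delta\in\F_p^\times}$, such that
$$
Z\in C_{p,\ell}\quad(\ell\mid m_p''), \qquad \delta\in\alpha_{p,\ell}\,\psi_\ell(Z/\ell)\,(\F_p^\times)^\ell\quad(\ell\mid m_p').
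$$
There are at most $2B/m_p''$ possibilities for~$Z$, and for each of them ${(p-1)/m_p'}$ possibilities for~$\delta$. Hence ${|S_p|\le2B^{1+3\eta}\le N/4}$. A relevant point satisfies ${(\bar P,v\bmod p)\in S_p}$ whenever ${p\nmid v}$.

\subsection{Auxiliary Polynomials}

\begin{lemma}
\label{laux}
Given~$N$ monomials in $U,V$ of degree at most $3N/e_0$, one can find in time $\beta^{O(\beta)}B^{O(1)}$ a non-zero integral combination~$G$ of them such that ${G(u,v)=0}$ for every relevant point.
\end{lemma}

\begin{proof}
The combinations satisfying ${G(x(Z)\delta^2,\delta)=0}$ in~$\F_p$ for all ${p\in\PP}$ and all ${(Z,\delta)\in S_p}$ form a lattice of index at most~$Q^{N/4}$. By~(\ref{eschnorr}) we find in it ${G\ne0}$ with
$$
\log\|G\|\le\tfrac14\log Q+O(B^{1-2\eta}\log B).
$$
For a relevant point we have ${|u|,v\le\exp h}$, and ${3Nh/e_0=O(B^{1-2\eta})}$. So~(\ref{eq}) implies that ${|G(u,v)|<Q^{1/2}}$. On the other hand, $G(u,v)$ is divisible by ${Q/\gcd(Q,v)\ge Q\exp(-h)>Q^{1/2}}$. Hence it vanishes.
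\end{proof}

We first apply the lemma to~$N$ monomials of degree at most ${(2N)^{1/2}}$, which is less than $3N/e_0$, and factor the resulting polynomial. Let ${F\in\Z[U,V]}$ be one of its primitive irreducible factors, of degree ${e\le(2N)^{1/2}}$. It remains to find the relevant points with ${F(u,v)=0}$.

\subsection{Factors of Degree at Least~$e_0$}
Take the leading monomial of~$F$ in the graded lexicographic order. In each degree ${j\ge e}$, exactly~$e$ monomials are not divisible by it. So we can choose~$N$ such monomials of degree at most ${e+N/e\le3N/e\le3N/e_0}$. No non-zero combination of them is divisible by~$F$. Lemma~\ref{laux} therefore gives a polynomial~$G$, prime to~$F$, with ${G(u,v)=0}$. The integral solutions of ${F=G=0}$ are found from the resultants in time~$B^{O(1)}$.

\subsection{Factors of Degree Less than~$e_0$}
For ${p\in\PP}$ we compute
$$
\Sigma_p=\bigl\{x(Z):\ (Z,\delta)\in S_p,\ \ F(x(Z)\delta^2,\delta)=0\bigr\}.
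$$
We claim that ${|\Sigma_p|=O(e_0^2B^{8/9})}$. This is clear if ${m_p''\ge B^{1/9}}$. Otherwise ${m_p'\ge B^{1/9}}$, and, as its prime factors are at most~$B^\eta$, it has a divisor~$q$ with ${B^{1/9}\le q\le B^{1/8}}$. Choose ${\alpha\in\F_p^\times}$ congruent to $\alpha_{p,\ell}$ modulo $\ell$-th powers for all ${\ell\mid q}$. By~(\ref{echain}), every ${(Z,\delta)\in S_p}$ satisfies ${\delta\in\alpha\psi_q(Z/q)(\F_p^\times)^q}$. Since~$F$ is primitive, it is non-zero modulo~$p$, and the claim follows from Lemma~\ref{lweil}.

So all the~$\Sigma_p$ have at most~$D$ elements, where~$D$ is a positive integer with
$$
s^3hD=O\bigl(h^2e_0^2B^{8/9}\bigr)=O\bigl(B^{4/50+8/9+10\eta}\bigr)=O(B^{0.99}).
$$
By~(\ref{eq}), condition~(\ref{edec}) holds. Lemma~\ref{ldec} gives a non-zero polynomial vanishing at $x(P)$ for all relevant points with ${F(u,v)=0}$.

\subsection{The Running Time}
Computing the patterns and running through the choices takes time $\exp\bigl((s+y+\log B)^{O(1)}\bigr)$, and each choice costs $\beta^{O(\beta)}B^{O(1)}$. The total is $\exp\bigl(O_\eta(s^{c_2}+h^{c_2\eta})\bigr)$ with~$c_2$ absolute. Take ${\eta\le\min\{\eps,1\}/c_2}$. The initial increase of~$h$ then only enlarges the absolute exponent of~$s$ and the implied constant. This proves Theorem~\ref{tsub}. \qed

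\section{On Descent and Sieving}
\label{sdisc}

Descent in its usual form writes down a covering of~$E$ and searches on it, where the points are smaller. We use coverings of order larger than~$h$, but never write down their equations: only their constituents of prime order are handled, and only through their reductions. The cosets of $ME(\F_\gp)$ are the objects of the Mordell--Weil sieve (see Bruin and Stoll~\cite{BrS10}), which, however, takes generators as its input.

Lemma~\ref{ldec} is a variant of list decoding for Chinese remainder codes, due to Guruswami, Sahai and Sudan~\cite{GSS00}; Cohn and Heninger~\cite{CH15} extended Coppersmith's method to number fields. The sum $W(M,B)$ is the one in Gallagher's larger sieve~\cite{Ga71}. Exploiting the~$2^k$ divisors of~$M_k$ is Prachar's device, familiar from primality testing and from~\cite{AGP94}. Condition~(\ref{eref}) is an explicit descent along a theta group, and is closely related to the pairings of Mazur and Tate~\cite{MT83}. The choice of monomials modulo~$F$ in Section~\ref{ssub} comes from the determinant method of Bombieri and Pila~\cite{BP89}. What we believe to be new is the observation that descents of small order give enough congruence information for these tools to reconstruct a point.

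For an abelian variety of dimension~$g$, the analogue of Proposition~\ref{ppat} presents no new difficulty. But the groups of points modulo~$p$ have order about~$p^g$, and Lemma~\ref{ldec} needs sets of fewer than~$p$ elements. One would need many primes at which the order has a smooth divisor larger than~$p^{g-1}$. We do not know how to produce them for ${g\ge2}$, even under the Generalized Riemann Hypothesis.

\end{document}
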